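\documentclass{amsart}
\usepackage[a4paper,hmargin=3cm,vmargin=3.5cm]{geometry}
\usepackage{amssymb}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\la}{\lambda}
\newcommand{\Sg}{\Sigma}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isoperimetric regions in sub-Riemannian spheres]
{Isoperimetric regions in sub-Riemannian spheres and a L\'evy--Gromov
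inequality for Sasakian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the isoperimetric problem in the sub-Riemannian sphere $\sph^3$, and in
$\sph^{2n+1}$ for every $n$. Among all measurable sets of a given volume, the
horizontal perimeter is minimized exactly by the regions bounded by Pansu
spheres. No regularity or symmetry is assumed.

More generally, we prove that the normalized sub-Riemannian isoperimetric
profile of a closed Sasakian $(2n+1)$-manifold with $\Ric\geq 2n$ is at least
that of $\sph^{2n+1}$, and that equality for a single volume characterizes the
sphere. The method also solves the isoperimetric problem in the Berger spheres
obtained by lengthening the Hopf fibers.
\end{abstract}

\maketitle

\section{Introduction}

A contact sub-Riemannian manifold carries a natural volume and a horizontal
perimeter, and so it has an isoperimetric problem. The Euler--Lagrange equation
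of this problem is degenerate, and there is no general regularity theory for the
minimizers. A classification of the smooth critical points therefore identifies
the solutions only under an a priori hypothesis.

The best understood example is the Heisenberg group. Pansu \cite{pansu}
conjectured the shape of the solutions in $\mathbb{H}^1$, and Ritor\'e and
Rosales \cite{rr} confirmed it for $C^2$ boundaries. Chen, Kao and Lien
\cite{ckl1}, \cite{ckl2} have recently proved the conjecture for arbitrary sets
in every $\mathbb{H}^n$. Espinar and Mira \cite{em} have solved the Riemannian
problem in $\mathrm{Nil}_3$.

In the sub-Riemannian $3$-sphere, Hurtado and Rosales \cite{hr1} classified the
complete volume-preserving area-stationary $C^2$ surfaces with non-empty singular
set. Their theorem implies that an isoperimetric boundary which is $C^2$ and has
a singular point is either a \emph{Pansu sphere} $\cS_\la$ or a member of a
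family $\mathcal{C}_{\mu,\la}$ of surfaces with singular curves. They later used
stability to show that only the spheres occur among $C^2$ boundaries \cite{hr2},
and they obtained minimizing properties of $\cS_\la$ in restricted classes of
competitors by calibration \cite{hr3}. A non-sharp inequality is due to Chanillo
and Yang \cite{cy}. To our knowledge, the problem for arbitrary sets has remained
open.

In this paper we remove all hypotheses on the competitors. We prove that every
measurable set $E\subset\sph^3$ satisfies
\[
P(E)\geq\pi^2\sin^3r\qquad\text{if}\qquad
|E|=\tfrac{\pi^2}{2}\,(2-3\cos r+\cos^3r),\quad 0<r<\pi,
\]
\emph{with equality if and only if $E$ is bounded by a Pansu sphere}. This is a
special case of a comparison theorem in all dimensions. Let $I$ be the perimeter
of the Pansu spheres of $\sph^{2n+1}$ as a function of the enclosed volume; it is
computed in Section~\ref{sec:prelim}. \emph{If $M$ is a closed connected Sasakian
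$(2n+1)$-manifold with $\Ric\geq2n$, and $\mu=|M|/|\sph^{2n+1}|$, then}
\[
P(E)\geq\mu\,I(|E|/\mu)\qquad\text{for every measurable }E\subset M.
\]
\emph{Equality holds with $0<|E|<|M|$ if and only if $M$ is the standard sphere
and $E$ is bounded by a Pansu sphere.}

In Section~\ref{sec:minimizers} we approximate $P$ by Riemannian perimeters
$P_\tau$ and derive identities on the boundary of their minimizers. The main
point is that the deviation from the model enters the second variation through a
positive quadratic term and one linear term. The Codazzi equation turns the
linear term into a smaller quadratic one. Only the Ricci curvature appears in
these computations. In Section~\ref{sec:inequality} we deduce the inequality, see
Theorem~\ref{th:ineq}.

In Section~\ref{sec:classification} we treat the equality case, see
Theorems~\ref{th:sphere} and~\ref{th:rigid}. We first show that any isoperimetric
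region satisfies $P_\tau-P=O(\tau^{-2})$. This allows us to approximate it by
Riemannian minimizers with a penalty of size $\tau^{-2}$, and the boundaries of
these minimizers concentrate on a single Pansu sphere.

In the last section we prove the sharp inequality for each $P_\tau$ with
$\tau>1$. In particular, Theorem~\ref{th:berger} solves the isoperimetric problem
in the Berger spheres with long fibers, in all dimensions. Torralbo and Urbano
\cite{tu} had solved it in dimension three for $1/3\leq\tau^2<1$. We do not treat
the range $\tau<1$.

Several of our tools come from earlier work. Comparing isoperimetric profiles
through the second variation goes back to Bavard and Pansu \cite{bp}, see also
Bayle \cite{bayle}. Three devices appear in \cite{ckl1}, \cite{ckl2} for the
Heisenberg group: subtracting the profile from an elliptic perimeter and adding a
small penalty, reconstructing the center of a model sphere from a point and a
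normal, and testing the second variation with functions of this center. The test
function $1+t\arctan t$ was introduced by Torralbo and Urbano on constant mean
curvature spheres. It is applied to general surfaces in \cite{em} and, in its
sub-Riemannian form, in \cite{ckl1}. Both papers contain three-dimensional
versions of our identity \eqref{eq:I} with $\phi=\theta$ and combine it with the
Cauchy--Schwarz inequality. Our proofs do not rely on the results of these
papers.

\section{Preliminaries}
\label{sec:prelim}

Let $(M,g)$ be a closed connected \emph{Sasakian manifold} of dimension
$2n+1\geq3$, with Levi-Civita connection $D$. This means that there is a unit
Killing field $V$, with dual form $\eta$, such that $JX:=D_XV$ satisfies
$(D_XJ)Z=\eta(Z)X-g(X,Z)V$. The \emph{horizontal distribution} $V^\perp$ is a
contact distribution on which $J$ is an orthogonal complex structure. We write
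$X_h$ for the horizontal part of $X$. The tensor $\cR:=\Ric-2n\,g$ satisfies
$\cR(V,\cdot)=0$ and $\cR(X,JX)=0$, see \cite[Ch.~7]{bg}.

\emph{We assume throughout that $\cR\geq0$.} For $n=1$ this says that the Webster
curvature is at least that of $\sph^3$. The model is the unit sphere
$\sph^{2n+1}\subset\mathbb{C}^{n+1}$, where $V(p)=ip$, $JX=iX_h$ and $\cR=0$.

For $\tau\geq1$ consider the metric
$g_\tau=\ip{\cdot,\cdot}:=g+(\tau^2-1)\,\eta\otimes\eta$ and its unit Killing
field $\xi=V/\tau$. The connection and the Ricci tensor of $g_\tau$ satisfy
\begin{gather}
\label{eq:conn}
D^\tau_XZ=D_XZ+(\tau^2-1)\big(\eta(X)JZ+\eta(Z)JX\big),\\
\label{eq:struct}
D^\tau_X\xi=\tau JX,\qquad
(D^\tau_XJ)Z=\tau\big(\ip{Z,\xi}X-\ip{X,Z}\xi\big),\\
\label{eq:ric}
\Ric_\tau(X,Z)=2n\tau^2\ip{X,Z}-(2n+2)(\tau^2-1)\ip{X_h,Z_h}+\cR(X,Z).
\end{gather}

We denote by $|E|$ the $g$-volume of a measurable set, and we identify sets that
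differ by a null set. The \emph{horizontal perimeter} $P(E)$ is the supremum of
$\int_E\divv X$ over the $C^1$ horizontal fields with $|X|\leq1$. The supremum
over all $C^1$ fields with $g_\tau(X,X)\leq1$ is denoted by $P_\tau(E)$. It
equals $\tau^{-1}$ times the Riemannian perimeter in $(M,g_\tau)$.

These functionals are lower semicontinuous in $L^1$. We have $P\leq P_\tau$, and
$P_\tau(E)\to P(E)$ as $\tau\to\infty$ if $E$ is smooth. If $P(E)<\infty$, then
there are smooth sets $E_j\to E$ in $L^1$ with $P(E_j)\to P(E)$. This follows
from the strict approximation by smooth functions in \cite{agm}, the coarea
formula and Sard's theorem.

Now we describe the model regions. Let $(\cdot,\cdot)$ be the Hermitian product
of $\mathbb{C}^{n+1}$, linear in the first entry. For $\la\in\mathbb{R}$ put
$k=\la/\sqrt{1+\la^2}$ and
\[
z_k(\alpha)=e^{-ik\alpha}(\cos\alpha+ik\sin\alpha),\qquad\alpha\in[0,\pi].
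\]
Then $z_k'=-(1-k^2)\sin\alpha\,e^{-ik\alpha}$ and
$1-|z_k|^2=(1-k^2)\sin^2\alpha$. Hence $z_k$ is a simple arc which cuts the unit
disc into two pieces. The \emph{Pansu sphere} with pole $c\in\sph^{2n+1}$ is
\[
\cS_\la(c)=\{p\in\sph^{2n+1};\ (p,c)\in z_k([0,\pi])\}.
\]
For $n=1$ this is the sphere $\cS_\la$ of \cite[\S5.1]{hr1}. Each of the two
components of its complement is called a \emph{Pansu ball}.

Put $\omega_n=|\sph^{2n-1}|\int_0^\pi\sin^{2n}\alpha\,d\alpha$, and define $I$ on
$[0,|\sph^{2n+1}|]$ by
\begin{equation}
\label{eq:profile}
I(v)=\omega_n\sin^{2n+1}r,\qquad
v=\frac{2n+1}{2n}\,\omega_n\int_0^r\sin^{2n+1}\alpha\,d\alpha,\qquad
r\in[0,\pi].
\end{equation}
The function $I$ is symmetric and strictly concave, $I'=2n\cot r$, and $G=I$
solves
\begin{equation}
\label{eq:ode}
G\,G''=-\frac{4n^2+(G')^2}{2n+1}.
\end{equation}
So do the functions $\mu\,I((v_0\pm v)/\mu)$ for $\mu>0$.

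\begin{lemma}
\label{lem:pansu}
Every Pansu ball $E$ satisfies $P(E)=I(|E|)$. Every volume in
$(0,|\sph^{2n+1}|)$ is attained by a Pansu ball.
\end{lemma}

\begin{proof}
The map $p\mapsto z=(p,c)$ pushes the volume forward to
$|\sph^{2n-1}|(1-|z|^2)^{n-1}$ times Lebesgue measure on the disc. The horizontal
gradient of a function $u(z)$ has norm $(1-|z|^2)^{1/2}|\nabla u|$. Therefore,
with $k=\cos r$,
\[
P(E)=|\sph^{2n-1}|\int_0^\pi(1-|z_k|^2)^{n-1/2}\,|z_k'|\,d\alpha
=\omega_n\sin^{2n+1}r.
\]
The Jacobian of $(\alpha,k)\mapsto z_k(\alpha)$ has constant sign and modulus
$(1-k^2)\sin\alpha\,(\sin\alpha-\alpha\cos\alpha)$. Thus the volume $v$ of the
component that shrinks to a point as $k\to1$ satisfies
\[
-\frac{dv}{dk}=|\sph^{2n-1}|(1-k^2)^n\int_0^\pi\sin^{2n-1}\alpha\,
(\sin\alpha-\alpha\cos\alpha)\,d\alpha=\frac{2n+1}{2n}\,\omega_n(1-k^2)^n.
\]
This gives \eqref{eq:profile}. The other component is covered by the symmetry of
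$I$.
\end{proof}

\section{Minimizers of the Riemannian approximations}
\label{sec:minimizers}

Fix $\tau>1$, $\delta\geq0$, $h\in C^\infty(M)$, and a smooth function $G$ on an
open subinterval of $(0,|M|)$. In this section $\Om$ minimizes
\[
\cF(\Om)=P_\tau(\Om)-G(|\Om|)+\delta\int_\Om h
\]
among the sets with volume in that interval. We evaluate $G$, $G'$ and $G''$ at
$|\Om|$, and we put $\la=G'/(2n)$.

When $\delta>0$ we assume that $\tau\geq2$ and that $\delta$ is small. The
constants $C$, and those implicit in $O(\delta)$, depend only on $n$, the $C^1$
norm of $h$ in $(M,g)$, and a bound for $|\la|$. In particular \emph{they do not
depend on $\tau$}.

For perturbations $\Om'$ in small balls we have
$P_\tau(\Om)\leq P_\tau(\Om')+\Lambda|\Om\triangle\Om'|$ for some $\Lambda$. By
the regularity theory for such sets, see \cite[Part III]{maggi} and
\cite{simmons}, $\partial\Om$ is the union of a smooth hypersurface $\Sg$ and a
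compact set of Hausdorff dimension at most $2n-7$, which is empty for $n\leq3$.
The area of $\Sg$ in balls of radius $r$ is $O(r^{2n})$. Consequently there are
Lipschitz functions $0\leq\chi_i\leq1$ with compact support in $\Sg$ such that
$\chi_i\to1$ pointwise and $\int|\nabla\chi_i|^2\to0$, see \cite[\S3]{mr}.

We use the metric $g_\tau$ on $\Sg$. Integrals without a domain are taken over
$\Sg$ with respect to $\tau^{-1}$ times its Riemannian measure, so that
$A:=\int1=P_\tau(\Om)>0$. Let $N$ be the inner unit normal, $S=-D^\tau N$ the
shape operator, and $H=\tr S/(2n)$. Put
\[
q=|S|^2+\Ric_\tau(N,N)+\delta N(h),\qquad L=\Delta+q.
\]
The first derivative of $\cF$ for the normal speed $u$ is
$-\int u\,(2nH-G'+\delta h)$. Hence the first and second variations give
\begin{equation}
\label{eq:var}
2n(H-\la)=-\delta h,\qquad
Q(u):=\int|\nabla u|^2-qu^2\ \geq\ G''\Big(\int u\Big)^2
\end{equation}
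for $u$ with compact support in $\Sg$.

Taking $u=\chi_i$ shows that $\int|S|^2<\infty$. The same cutoffs then extend
\eqref{eq:var} to bounded functions with $|\nabla u|=O(1+|S|)$. They also give
$\int\divv X=0$ for tangent fields with $|X|=O(1+|S|)$ and
$\divv X=O(1+|S|^2)$. All the functions and fields used below are of this kind.

Let $\nu=\ip{N,\xi}$. The fields $T=\xi-\nu N$ and $Y=JN$ are tangent to $\Sg$
and orthogonal, and $|T|^2=|Y|^2=1-\nu^2$. From \eqref{eq:struct} we get
\begin{equation}
\label{eq:basic}
\nabla\nu=-ST-\tau Y,\quad D^\tau_XY=\tau\nu X-JSX,\quad
\divv T=2nH\nu,\quad\divv Y=2n\tau\nu.
\end{equation}
We introduce the constants
\[
a=1+\la^2,\quad R=\la^2+\tau^2,\quad\beta=\frac{\tau^2-1}{R},\quad
\ga=\sqrt{\frac{\tau^2-1}{a}},\quad\kappa=\frac{\la\ga}{\tau}\in(-1,1),
\]
and the functions
\[
t=\ga\nu,\quad\theta=\arctan t,\quad F=1+t\theta,\quad b=\beta(1-\nu^2),\quad
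m=1-b=\frac{a(1+t^2)}{R}.
\]
Note that $0\leq b<1$ and $\ga^2m\cos^2\theta=\beta$. We will compare $S$ with
the symmetric operator
\[
S_0=\la\,\mathrm{Id}-\beta\big(\la(T\otimes T-Y\otimes Y)
+\tau(T\otimes Y+Y\otimes T)\big),
\]
which has trace $2n\la$. Finally we set
\begin{gather*}
B=S-S_0,\qquad\Theta=-\ga\cos^2\theta\,BT,\qquad
W=\frac{\ga}{R}(\la T+\tau Y),\\
\cE=\cos^2\theta\,|B|^2+2|\Theta|^2,\qquad
\ell=2\la\beta\cos^2\theta\,\big(\ip{BT,T}+\ip{BY,Y}\big),\\
\Phi=q\cos^2\theta+2|\nabla\theta|^2.
\end{gather*}
Since $|\ell|\leq2\sqrt2\,|\la|\cos^2\theta\,|B|$, we have
\begin{equation}
\label{eq:ell}
|\ell|\leq3|\la|\cos\theta\,\sqrt{\cE},\qquad\cE+\ell\geq-2\la^2.
\end{equation}

\begin{lemma}
\label{lem:identities}
The following identities hold on $\Sg$.
\begin{itemize}
\item[(i)] $\nabla\theta=\Theta-aW$, \ $a|W|^2=b$, \ and \
$\divv W=2nt\,(1+O(\delta))$.
\item[(ii)] $LF=\Phi+O(\delta)$ \ and \ $\Delta\theta=-t\,\Phi+O(\delta)$.
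\item[(iii)] $\Phi=2na+\cE+\ell+\cos^2\theta\,\cR(N,N)+O(\delta)$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $S_0T=\la mT-\tau bY$. Hence \eqref{eq:basic} gives
\begin{equation}
\label{eq:gradnu}
\nabla\nu=-m(\la T+\tau Y)-BT,\qquad
\divv W=2nt\,\big(1+\la(H-\la)/R\big).
\end{equation}
As $\nabla\theta=\ga\cos^2\theta\,\nabla\nu$, this proves (i).

Since $\xi$ is a Killing field,
$\Delta\nu+(|S|^2+\Ric_\tau(N,N))\nu=-2n\,T(H)=\delta\,T(h)$. Thus
$L\nu=\delta\,\xi(h)$, and $Lt=\delta(\ga/\tau)V(h)=O(\delta)$. As a function of
$t$, $F$ has bounded derivative $F_t$ and satisfies $F_{tt}=2\cos^4\theta$ and
$F-tF_t=\cos^2\theta$. So (ii) follows from
\[
LF=F_{tt}|\nabla t|^2+q(F-tF_t)+F_t\,Lt,\qquad
\Delta\theta=\cos^2\theta\,(Lt-qt)-2t|\nabla\theta|^2.
\]

To prove (iii) we expand $\Phi$ in powers of $B$. By \eqref{eq:ric} and the
equality $|S_0|^2=2n\la^2+2Rb^2$,
\[
|S_0|^2+\Ric_\tau(N,N)=2Rm(n-b)+\cR(N,N).
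\]
Apart from $\cR$ and $\delta N(h)$, the terms of order zero therefore add up to
$2a(n-b)+2ab=2na$. The quadratic terms give $\cE$. The linear terms are
\begin{align*}
2\cos^2\theta\,\ip{S_0,B}&=2\cos^2\theta\,\big(\la\tr B
-\beta\la\ip{BT,T}+\beta\la\ip{BY,Y}-2\beta\tau\ip{BT,Y}\big),\\
-4a\ip{W,\Theta}&=4\beta\cos^2\theta\,\big(\la\ip{BT,T}+\tau\ip{BT,Y}\big).
\end{align*}
Their sum is $\ell+2\la\cos^2\theta\,\tr B$, and $\tr B=-\delta h$.
\end{proof}

Let $\phi=\phi(\theta)$ be a smooth function. Integrating the divergences of
$\phi W$ and $\phi\nabla\theta$ we obtain
\begin{gather}
\label{eq:I}
\int2nt\phi\,(1+O(\delta))=-\int\phi'\,\ip{W,\nabla\theta}
=\int\phi'\,\big(b-\ip{W,\Theta}\big),\\
\label{eq:II}
\int\phi'\,|\nabla\theta|^2=\int\phi\,\big(t\,\Phi+O(\delta)\big).
\end{gather}

When $n=1$ the term $\ell$ is a multiple of $\tr B$. In higher dimensions it need
not vanish, and the next lemma controls it in the mean.

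\begin{lemma}
\label{lem:codazzi}
We have
\[
\int\Phi\geq2naA+\frac14\int\cE-C\delta\int F.
\]
If $\delta=0$, then $\int w\,\Phi\geq2na\int w$ for every smooth
$w=w(\theta)\geq0$.
\end{lemma}

\begin{proof}
Consider the tangent field
\[
U=SY+\tau T-2\la Y=m(\tau T-\la Y)+BY.
\]
By \eqref{eq:ric} we have $\Ric_\tau(N,Y)=0$, so the Codazzi equation gives
$\ip{\divv S,Y}=2n\,Y(H)$. Using \eqref{eq:basic} and the skew-symmetry of $J$,
we get $\divv(SY)=2n\,Y(H)+2nH\tau\nu$. Therefore
\[
\divv U=2n\big(Y(H)+2\tau\nu(H-\la)\big)=O(\delta)\,F.
\]
On the other hand, \eqref{eq:gradnu} yields
\[
-\ip{\nabla\nu,U}=m\tau\big(\ip{BT,T}+\ip{BY,Y}\big)+\ip{BT,BY}.
\]
After multiplying by $2\kappa\ga\cos^4\theta$ this becomes
\[
\ell=2\kappa\cos^2\theta\,\ip{\Theta,BY}
-2\kappa\cos^2\theta\,\ip{\nabla\theta,U}.
\]
The first term on the right has modulus at most
$2|\Theta|\cos\theta\,|B|\leq\cE/\sqrt2\leq3\cE/4$. Let $\psi(\theta)$ be the
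primitive of $w\cos^2\theta$ with $\psi(0)=0$. Integration by parts gives
\[
\int w\,(\cE+\ell)\geq\frac14\int w\,\cE+2\kappa\int\psi\,\divv U.
\]
Both claims now follow from Lemma~\ref{lem:identities} (iii) and $\cR\geq0$.
\end{proof}

\section{The sharp isoperimetric inequality}
\label{sec:inequality}

In this section we insert $F$ into the second variation. We keep the previous
notation and put
\[
\cD=\int\Big(1+\frac{|\nabla\theta|^2}{2na}\Big).
\]

\begin{proposition}
\label{prop:key}
The minimizer $\Om$ satisfies
\begin{gather}
\label{eq:key1}
2na\,\cD+\frac14\int\cE-C\delta\,\cD\ \leq\ -G''\Big(\int F\Big)^2,\\
\label{eq:key2}
\Big(\int F\Big)^2\leq(1+C\delta)\,\frac{2n+1}{2n}\,A\,\cD.
\end{gather}
In particular, if $G>0$ solves \eqref{eq:ode}, then
\begin{equation}
\label{eq:key3}
\frac14\int\cE\leq\Big(2na\Big(\frac AG-1\Big)
+C\delta\Big(1+\frac AG\Big)\Big)\,\cD.
\end{equation}
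\end{proposition}

\begin{proof}
Take $\phi=\theta$ in \eqref{eq:I}. Since $|W|\leq a^{-1/2}$, the Cauchy--Schwarz
inequality gives
\[
(1-C\delta)\int F\leq\int\Big(1+\frac{|\nabla\theta|}{2n\sqrt a}\Big)
\leq\Big(\frac{2n+1}{2n}\,A\Big)^{1/2}\cD^{1/2}.
\]
This is \eqref{eq:key2}, and it implies $\int F\leq C\cD$. By
Lemma~\ref{lem:identities} (ii) and \eqref{eq:II} with $\phi=\theta$,
\[
-Q(F)=\int F\,LF=\int(1+t\theta)\,\Phi+O(\delta)\int F
=\int\big(\Phi+|\nabla\theta|^2\big)+O(\delta)\int F.
\]
Now \eqref{eq:key1} follows from Lemma~\ref{lem:codazzi} and \eqref{eq:var}.
Finally, \eqref{eq:ode} reads $-G''=4n^2a/((2n+1)G)$, which gives
\eqref{eq:key3}.
\end{proof}

\begin{lemma}
\label{lem:comparison}
Let $G$ be continuous on $[v_1,v_2]\subset[0,|M|]$, and a positive solution of
\eqref{eq:ode} on $(v_1,v_2)$. If $P(E)\geq G(|E|)$ whenever
$|E|\in\{v_1,v_2\}$, then the same holds whenever $|E|\in[v_1,v_2]$.
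\end{lemma}

\begin{proof}
Fix $\tau>1$. By compactness in $BV$, the functional $P_\tau(\Om)-G(|\Om|)$ has a
minimizer among the sets with volume in $[v_1,v_2]$. Suppose that the minimum is
negative. As $P_\tau\geq P$, the minimizer has volume in $(v_1,v_2)$, and $A<G$.
This contradicts \eqref{eq:key3} with $\delta=0$. Hence $P_\tau(E)\geq G(|E|)$
for all $\tau>1$. Letting $\tau\to\infty$ proves the claim for smooth sets, and
the general case follows by approximation.
\end{proof}

We apply the lemma to $G(v)=\mu I(v/\mu)$ on $[0,|M|]$. This function vanishes at
both endpoints, so we obtain our first main result.

\begin{theorem}
\label{th:ineq}
Let $M$ be a closed connected Sasakian manifold of dimension $2n+1$ with
$\Ric\geq2n$, and let $\mu=|M|/|\sph^{2n+1}|$. Then every measurable set
$E\subset M$ satisfies
\[
P(E)\geq\mu\,I(|E|/\mu).
\]
In particular, the Pansu balls are isoperimetric regions in $\sph^{2n+1}$.
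\end{theorem}

\begin{remark}
By \eqref{eq:profile}, the normalized profile of the sub-Riemannian $\sph^{2n+1}$
is that of the round sphere of dimension $2n+2$ and radius $(2n+1)/(2n)$. Here
$2n+2$ is the Hausdorff dimension of the Carnot--Carath\'eodory distance.
\end{remark}

\section{Classification of the isoperimetric regions}
\label{sec:classification}

In this section we determine when equality holds in Theorem~\ref{th:ineq}. In the
first two subsections $M=\sph^{2n+1}$.

\subsection{The center map}

For a $g_\tau$-unit vector $N$ at $p\in\sph^{2n+1}$ we define
\begin{equation}
\label{eq:center}
c(p,N)=a^{-1/2}e^{-i\kappa\theta}\cos\theta\ \mathbf{u},\qquad
\mathbf{u}=(\tau\nu-i\la)\,p-Y\in\mathbb{C}^{n+1}.
\end{equation}
Since $|\mathbf{u}|^2=a(1+t^2)$, we have $c\in\sph^{2n+1}$. Moreover,
\begin{equation}
\label{eq:zeta}
(p,c)=\zeta(\nu):=a^{-1/2}e^{i\kappa\theta}\cos\theta\,(\tau\nu+i\la).
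\end{equation}

\begin{lemma}
\label{lem:center}
On any hypersurface with unit normal $N$, and for any tangent vector $X$,
\begin{equation}
\label{eq:dc}
dc(X)=a^{-1/2}e^{-i\kappa\theta}\cos\theta\,\Big(JBX-\frac{\ip{BT,X}}{\tau m}
\,\big(p+\beta(\tau\nu+i\la)Y\big)\Big).
\end{equation}
If $\tau\geq2$, then $|\nabla c|^2\leq C\cE$.
\end{lemma}

\begin{proof}
Put $x=\ip{X,T}$, $y=\ip{X,Y}$ and $\rho=\la x+\tau y$. By \eqref{eq:conn} and
\eqref{eq:basic}, the derivative of $Y$ in $\mathbb{C}^{n+1}$ is
\[
dY(X)=\tau\nu X-JSX-i\,\frac{\tau^2-1}{\tau}\,xY-yp.
\]
We also have $iX=JX-xp/\tau$, $JT=-\nu Y$ and $JY=iY$. The last two equalities
give $J(S_0X-\la X)=\beta(\nu\rho-i\tau x+i\la y)Y$. Hence
\[
d\mathbf{u}(X)=\Big(\tau\,d\nu(X)+\frac\rho\tau\Big)p
+\frac{\beta\rho}{\tau}(\tau\nu+i\la)Y+JBX.
\]
The logarithmic differential of $e^{-i\kappa\theta}\cos\theta$ is
$-\beta(\tau m)^{-1}(\tau\nu+i\la)\,d\nu$, and
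$\beta(\tau^2\nu^2+\la^2)=\tau^2m-1$. Therefore
\[
\frac{a^{1/2}e^{i\kappa\theta}}{\cos\theta}\,dc(X)=JBX
+\frac{d\nu(X)+m\rho}{\tau m}\,\big(p+\beta(\tau\nu+i\la)Y\big).
\]
By \eqref{eq:gradnu} we have $d\nu(X)+m\rho=-\ip{BT,X}$, which proves
\eqref{eq:dc}. The estimate follows because
$|p+\beta(\tau\nu+i\la)Y|\leq\sqrt{2a}/\cos\theta$ and
$|BT|/(\tau m)=R|\Theta|/(\tau\ga a)\leq C|\Theta|$.
\end{proof}

\begin{lemma}
\label{lem:poincare}
Let $\Om$ be a minimizer as in Section~\ref{sec:minimizers}, and let
$\bar c=\int Fc\big/\!\int F$. Then
\[
\int|c-\bar c|^2\leq\int F^2|\nabla c|^2.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:identities} and \eqref{eq:ell} we have
$LF\geq2na-2\la^2-C\delta\geq1$. Let $\varphi$ be a real coordinate of
$c-\bar c$. As $\int F\varphi=0$, inequality \eqref{eq:var} gives
\[
0\leq Q(F\varphi)=\int F^2|\nabla\varphi|^2-\varphi^2F\,LF
\leq\int F^2|\nabla\varphi|^2-\varphi^2.
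\]
We sum over the coordinates.
\end{proof}

\subsection{Isoperimetric regions in the sphere}

Fix a smooth function $h$ and sequences $\tau_j\to\infty$ and $\delta_j\to0^+$.
Let $\Om_j$ minimize
\[
\cF_j(\Om)=P_{\tau_j}(\Om)-I(|\Om|)+\delta_j\int_\Om h
\]
among all measurable sets. Integrals over its regular boundary $\Sg_j$ are
denoted by $\int_j$, and the integrands are the quantities of
Section~\ref{sec:minimizers} associated to $\Om_j$.

\begin{lemma}
\label{lem:limit}
Suppose that $|\Om_j|\to v\in(0,|\sph^{2n+1}|)$, and put
$a_\infty=1+I'(v)^2/(4n^2)$. Then the following hold.
\begin{itemize}
\item[(i)] $A_j\to I(v)$ and $\int_j\cE\to0$.
\item[(ii)] The distributions of $\theta$ converge weakly to the multiple $\fm$
of $\cos^{2n}\theta\,d\theta$ on $(-\pi/2,\pi/2)$ with total mass $I(v)$.
Moreover, $\int t^2\,d\fm=I(v)/(2n-1)$.
\item[(iii)] A subsequence of $\Om_j$ converges in $L^1$ to a set $\Om$ such that
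\[
P_\sigma(\Om)\leq I(v)+\frac{a_\infty I(v)}{2(2n-1)\,\sigma^2}
\qquad\text{for all }\sigma\geq1.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Theorem~\ref{th:ineq} and a comparison with the empty set give
$A_j=I(|\Om_j|)+O(\delta_j)$. By \eqref{eq:key3} and
Lemma~\ref{lem:identities} (i),
\[
\int_j\cE\leq O(\delta_j)\,\cD_j\leq O(\delta_j)\Big(A_j+\int_j\cE\Big).
\]
This proves (i).

By \eqref{eq:key2} the integrals $\int_jF$ are bounded. Hence the distributions
of $\theta$ are tight in $(-\pi/2,\pi/2)$. Also $\int_jm\to0$, since
$m\leq C(1+|t|)/\tau_j$. So \eqref{eq:I} gives
\begin{equation}
\label{eq:weak}
\int_j(2nt\phi-\phi')\longrightarrow0\qquad
\text{for all }\phi\in C^\infty[-\pi/2,\pi/2].
\end{equation}
Take $\phi=\psi\cos^{-2n}\theta$, where $\psi$ has compact support. We find that
every weak limit $\fm$ satisfies $\int\psi'\cos^{-2n}\theta\,d\fm=0$, so it is
the stated measure. Integration by parts shows that
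$\int(2nt\phi-\phi')\,d\fm=0$ for $\phi=t$ and for $\phi=\theta$. The first
choice completes the proof of (ii).

The second choice and \eqref{eq:weak} give $\int_jt\theta\to\int t\theta\,d\fm$.
Thus $|t|$ is uniformly integrable along the sequence. From the definition of the
perimeters,
\begin{equation}
\label{eq:Psigma}
P(\Om_j)=\int_j\sqrt{1-\nu^2},\qquad
P_\sigma(\Om_j)=\int_j\sqrt{1-\nu^2+\tau_j^2\nu^2/\sigma^2}.
\end{equation}
Since $\tau_j^2/\ga_j^2\to a_\infty$, we deduce that
\[
\limsup_jP_\sigma(\Om_j)\leq\int\sqrt{1+a_\infty t^2/\sigma^2}\,d\fm
\leq I(v)+\frac{a_\infty}{2\sigma^2}\int t^2\,d\fm.
\]
For $\sigma=1$ this gives compactness in $L^1$. Lower semicontinuity then
yields~(iii).
\end{proof}

\begin{proposition}
\label{prop:ball}
If $\delta_j=\tau_j^{-2}$, then the set $\Om$ in Lemma~\ref{lem:limit} is a Pansu
ball.
\end{proposition}

\begin{proof}
We first show that $t^2$ is uniformly integrable. By Theorem~\ref{th:ineq} and
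\eqref{eq:Psigma},
\[
A_j-I(|\Om_j|)\geq A_j-P(\Om_j)\geq\frac12\int_j\nu^2
\geq\frac{a_j}{2\tau_j^2}\int_jt^2.
\]
We combine this with $\cF_j(\Om_j)\leq\cF_j(\Om)$ and with
Lemma~\ref{lem:limit} (iii) for $\sigma=\tau_j$. After multiplying by $\tau_j^2$
we get
\[
\frac{a_j}{2}\int_jt^2+\int_{\Om_j}h\leq
\frac{a_\infty}{2}\int t^2\,d\fm+\int_\Om h.
\]
Hence $\limsup\int_jt^2\leq\int t^2\,d\fm$. Together with the weak convergence to
$\fm$, this proves the uniform integrability.

Next we show that $\int_jt^2\cE\to0$. We have $0\leq b<1$, and $b\to1$ uniformly
where $t$ is bounded. Therefore
\[
\int_j\big((1+t^2)\,b-2nt^2\big)\longrightarrow
\int\big(1-(2n-1)t^2\big)\,d\fm=0.
\]
Equation \eqref{eq:I} with $\phi=t$ then gives $\int_j(1+t^2)\ip{W,\Theta}\to0$.
Now take $\phi=t$ in \eqref{eq:II}, and use Lemma~\ref{lem:identities} (iii) and
$|\nabla\theta|^2=ab-2a\ip{W,\Theta}+|\Theta|^2$. We obtain
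\[
\int_jt^2(\cE+\ell)=\int_j(1+t^2)\,|\Theta|^2+o(1).
\]
Here $|\Theta|^2\leq\cE/2$. Moreover $\int_jt^2|\ell|\leq C\int_j|t|\sqrt\cE\to0$
by \eqref{eq:ell} and the Cauchy--Schwarz inequality. The claim follows.

As $F^2\leq C(1+t^2)$, Lemmas~\ref{lem:center} and~\ref{lem:poincare} show that,
along a subsequence, $\int_j|c-c_\infty|^2\to0$ for some
$c_\infty\in\sph^{2n+1}$. Put $\la=\lim\la_j$ and $k=\la/\sqrt{1+\la^2}$. The
expression in \eqref{eq:zeta} converges, uniformly in $\theta$, to
\[
e^{ik\theta}(\sin\theta+ik\cos\theta)=e^{ik\pi/2}\,z_k(\pi/2-\theta).
\]
Hence the measure of $\Sg_j$ outside any neighborhood of the Pansu sphere
$\cS=\cS_\la(e^{ik\pi/2}c_\infty)$ tends to zero. It follows that the horizontal
derivatives of $\mathbf{1}_\Om$ vanish off $\cS$. Since the horizontal
distribution is bracket generating, $\mathbf{1}_\Om$ is constant on each
component of $\sph^{2n+1}-\cS$. As $0<|\Om|<|\sph^{2n+1}|$, the set $\Om$ is one
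of these two components.
\end{proof}

\begin{theorem}
\label{th:sphere}
A measurable set $E\subset\sph^{2n+1}$ with $0<|E|<|\sph^{2n+1}|$ minimizes the
horizontal perimeter among the sets of its volume if and only if it is a Pansu
ball.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:pansu} and Theorem~\ref{th:ineq}, we only have to show that a
set with $P(E)=I(|E|)$ is a Pansu ball. For small $\eps>0$ choose a smooth
function $h_\eps$ with $\|h_\eps-(1-2\cdot\mathbf{1}_E)\|_{L^1}\leq\eps$. Then
every set $\Om$ satisfies
\begin{equation}
\label{eq:pin}
|\Om\triangle E|\leq\int_\Om h_\eps-\int_Eh_\eps+\eps.
\end{equation}

We claim that
\begin{equation}
\label{eq:rate}
P_\sigma(E)\leq I(|E|)+\omega_n\,\sigma^{-2}\qquad\text{for all }\sigma\geq1.
\end{equation}
Take smooth sets $E_j\to E$ with $P(E_j)\to P(E)$. Choose $\tau_j\to\infty$ so
fast that $P_{\tau_j}(E_j)-I(|E_j|)\to0$, and choose $\delta_j\to0^+$ such that
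this difference is at most $\delta_j^2$. Let $\Om_j$ minimize $\cF_j$ with
$h=h_\eps$. By Theorem~\ref{th:ineq},
\[
\delta_j\int_{\Om_j}h_\eps\leq\cF_j(\Om_j)\leq\cF_j(E_j)
\leq\delta_j^2+\delta_j\int_{E_j}h_\eps.
\]
So $\limsup|\Om_j\triangle E|\leq\eps$ by \eqref{eq:pin}, and
Lemma~\ref{lem:limit} applies to a subsequence. Note that
$a_\infty I(v)\leq\omega_n$ by \eqref{eq:profile}. We obtain a set $\Om$ with
$|\Om\triangle E|\leq\eps$ and $P_\sigma(\Om)\leq I(|\Om|)+\omega_n\sigma^{-2}$
for all $\sigma\geq1$. Letting $\eps\to0$ proves \eqref{eq:rate}.

Now let $\Om_j$ minimize $\cF_j$ with $\tau_j=j$, $\delta_j=j^{-2}$ and
$h=h_\eps/\eps$. From $\cF_j(\Om_j)\leq\cF_j(E)$, Theorem~\ref{th:ineq} and
\eqref{eq:rate} we get
\[
\int_{\Om_j}h_\eps\leq\eps\,\omega_n+\int_Eh_\eps.
\]
Thus $|\Om_j\triangle E|\leq(\omega_n+1)\eps$. By Proposition~\ref{prop:ball} a
subsequence converges to a Pansu ball, which satisfies the same bound. As $\eps$
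is arbitrary, $E$ is a limit of Pansu balls. Their poles lie in a compact set,
and their parameters $\la$ are bounded because $0<|E|<|\sph^{2n+1}|$. So $E$ is a
Pansu ball.
\end{proof}

\subsection{Rigidity of the ambient manifold}

\begin{theorem}
\label{th:rigid}
Suppose that equality holds in Theorem~\ref{th:ineq} for a set $E$ with
$0<|E|<|M|$. Then $M$ is isomorphic to the standard Sasakian sphere, and $E$ is a
Pansu ball.
\end{theorem}

\begin{proof}
By Bishop's theorem $\mu\leq1$. If $\mu=1$, then $(M,g)$ is the unit sphere, and
the unit Killing field $V$ is conjugate to $ip$ by an orthogonal map. In that
case Theorem~\ref{th:sphere} applies. We suppose that $\mu<1$ and derive a
contradiction.

Let $d=(2n+2)/(2n+1)$, so that $I(v)\sim C_nv^{1/d}$ as $v\to0$ for some $C_n>0$.
Fix $\eps>0$. Theorem~\ref{th:ineq} and the coarea formula give
\begin{equation}
\label{eq:sobolev}
\int|\nabla_hu|\geq(1-\eps)\,C_n\,\|u\|_{L^d}
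\end{equation}
for smooth functions $u\geq0$ on $\sph^{2n+1}$ with sufficiently small support.

By Darboux's theorem, each $p\in M$ has a neighborhood which embeds in
$\sph^{2n+1}$ preserving the contact forms, and hence the volumes. After a linear
symplectic change of the Darboux coordinates, the embedding is isometric at $p$.
So \eqref{eq:sobolev} holds, with $2\eps$ in place of $\eps$, for functions
supported near any given point of $M$. A finite partition of unity and smooth
approximation then give
\[
P(E')\geq(1-2\eps)\,C_n|E'|^{1/d}-C_\eps|E'|\qquad\text{for all }E'\subset M.
\]

On the other hand, $\mu I(v/\mu)\sim\mu^{1/(2n+2)}C_nv^{1/d}$ and $\mu<1$. Hence
there is $v_1\in(0,|E|)$ such that
\[
\inf\{P(E');\ |E'|=v_1\}>\mu I(v_1/\mu).
\]
Let $G(v)=\mu'I((|M|-v)/\mu')$, where $\mu'>\mu$ is so close to $\mu$ that
$G(v_1)$ is still below this infimum. Since $G(|M|)=0$,
Lemma~\ref{lem:comparison} on $[v_1,|M|]$ gives $P(E)\geq G(|E|)$. By the strict
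concavity and the symmetry of $I$ we have $G(|E|)>\mu I(|E|/\mu)$. This is a
contradiction.
\end{proof}

\section{Isoperimetric regions in Berger spheres}
\label{sec:berger}

In this section $\tau>1$ is fixed and $\delta=0$. We replace the constant in
\eqref{eq:key2} by its optimal value.

Regard $b$ as a function of $\theta\in[-\theta_0,\theta_0]$, where
$\theta_0=\arctan\ga$. Let $\bar b$ be its mean for the weight
$b^{n-1}\cos^{2n}\theta$, and put $K(\la)=1+\bar b/(2n)$. The identities in
Section~\ref{sec:minimizers} hold, with the same proofs, on any closed
hypersurface with $H=\la$.

\begin{lemma}
\label{lem:sharp}
On the boundary of a minimizer, or on a closed hypersurface with $H=\la$, we have
$(\int F)^2\leq KA\,\cD$. If $B=0$, then $\int F=KA$.
\end{lemma}

\begin{proof}
Define $\phi$ by
\[
b^n\cos^{2n}\theta\ \phi(\theta)
=\int_\theta^{\theta_0}(\bar b-b)\,b^{n-1}\cos^{2n}\alpha\,d\alpha.
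\]
The function $b$ is even, decreases on $[0,\theta_0]$, and has simple zeros at
$\pm\theta_0$. Hence $\phi$ is odd and smooth on $[-\theta_0,\theta_0]$, and
$t\phi\geq0$. As $b'=-2tm$, we have
\begin{equation}
\label{eq:phi}
2nt\phi-b\phi'=\bar b-b.
\end{equation}
Put $y=1-\phi'$. Differentiating \eqref{eq:phi} and eliminating $\phi$ gives
\[
\big((1+t^2)b+2t^2m+2nt^2\big)\,y-tb\,y'=(1+t^2)\,\bar b+2nt^2.
\]
The term $tb\,y'$ vanishes at the extrema of $y$, including those at the
endpoints. Moreover $\bar b>0$ and $(1+t^2)(\bar b-b)\leq(1+t^2)(b(0)-b)=t^2m$.
It follows that $0<y\leq1$.

By \eqref{eq:I} and \eqref{eq:phi} we have
$\int(b-\bar b)=\int\phi'\ip{W,\Theta}$. Using \eqref{eq:I} once more, now with
the function $\theta$, we get
\begin{equation}
\label{eq:intF}
\int F=A+\frac1{2n}\int\big(b-\ip{W,\Theta}\big)
=KA-\frac1{2n}\int y\,\ip{W,\Theta}.
\end{equation}
This proves the second claim.

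Equation \eqref{eq:II} and Lemma~\ref{lem:codazzi} with $w=t\phi$ give
$\int\phi'|\nabla\theta|^2\geq2na\int t\phi$. We expand $|\nabla\theta|^2$ and
use \eqref{eq:phi} to obtain
\[
\int\phi'|\Theta|^2\geq a\int(\bar b-b)+2a\int\phi'\ip{W,\Theta}
=a\int(b-\bar b).
\]
Consequently,
\[
\cD=2\int F-KA-\frac1{2n}\int(b-\bar b)+\frac1{2na}\int|\Theta|^2
\ \geq\ 2\int F-KA+\frac1{2na}\int y\,|\Theta|^2.
\]
By \eqref{eq:intF} and the Cauchy--Schwarz inequality, the last term is at least
$(\int F-KA)^2/(KA)$. Hence $\cD\geq(\int F)^2/(KA)$.
\end{proof}

Now we construct the model spheres. With $\zeta$ as in \eqref{eq:zeta}, put
\[
\cS^\tau_\la(c)=\{p\in\sph^{2n+1};\ (p,c)\in\zeta([-1,1])\}.
\]

\begin{lemma}
\label{lem:spheres}
The set $\cS_\la^\tau(c)$ is an embedded rotational sphere with $B=0$, and so it
has constant mean curvature $\la$ in $(\sph^{2n+1},g_\tau)$. The perimeter
$P_\tau$ of the regions bounded by these spheres is a function $I_\tau$ of their
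volume. This function is smooth and positive on $(0,|\sph^{2n+1}|)$, tends to
zero at both endpoints, and satisfies
\[
I_\tau'=2n\la,\qquad I_\tau\,I_\tau''=-2na/K(\la).
\]
\end{lemma}

\begin{proof}
The map \eqref{eq:center} on the unit tangent bundle is $U(n+1)$-equivariant.
Hence it is a submersion, with compact fibers of dimension $2n$ that depend
smoothly on $\la$. By \eqref{eq:dc}, the kernel of its differential contains the
vectors with $\dot p=X\perp N$ and $D^\tau_XN=-S_0X$. Counting dimensions, these
vectors form the whole kernel. So the fiber over $c$ projects to an immersed
hypersurface with normal $N$ and $B=0$, whose image is $\cS^\tau_\la(c)$.

The points $p$, $c$ and the number $\nu$ determine $N$. To prove embeddedness it
therefore suffices to show that $\zeta$ is injective. The quantity
$1-|\zeta|^2=(1-\nu^2)/(a(1+t^2))$ is strictly decreasing in $|\nu|$, and
$\zeta(-\nu)=-\overline{\zeta(\nu)}$. For $\nu>0$ we have
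$\operatorname{Re}\zeta(\nu)>0$, because
$\la\tan(\kappa\theta)\leq\la\kappa t=\kappa^2\tau\nu<\tau\nu$. Thus $\zeta$ is
injective.

Let $v(\la)$ and $A(\la)$ be the volume and the perimeter of the side into which
$N$ points. The other side corresponds to $(-\la,-c)$. The normal speed $u$ of
the family satisfies $Lu=2n$, and $LF=2na$ by Lemma~\ref{lem:identities}. Hence
$\int F=a\int u=-a\,v'(\la)$. By Lemma~\ref{lem:sharp} and the first variation of
the area,
\[
v'=-KA/a,\qquad A'=2n\la\,v'.
\]
So $v$ is strictly decreasing, and $A\to0$ as $\la\to\pm\infty$ because $K\geq1$.
The spheres shrink to points in these limits, so $v$ takes every value in
$(0,|\sph^{2n+1}|)$. The formulas for $I_\tau$ follow.
\end{proof}

\begin{theorem}
\label{th:berger}
Let $\tau>1$, and let $M$ and $\mu$ be as in Theorem~\ref{th:ineq}. Then
$P_\tau(E)\geq\mu\,I_\tau(|E|/\mu)$ for every measurable set $E\subset M$. The
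isoperimetric regions of the Berger sphere $(\sph^{2n+1},g_\tau)$ are exactly the
regions bounded by the spheres $\cS^\tau_\la(c)$.
\end{theorem}

\begin{proof}
Let $G(v)=\mu I_\tau(v/\mu)$, so that $-G''=2na/(KG)$. If a minimizer $\Om$ of
$P_\tau(\cdot)-G(|\cdot|)$ has $0<|\Om|<|M|$, then \eqref{eq:key1} and
Lemma~\ref{lem:sharp} give
\[
\frac14\int\cE\leq2na\Big(\frac AG-1\Big)\cD.
\]
Hence the minimum is not negative, which proves the inequality. By
Lemma~\ref{lem:spheres}, the regions bounded by the spheres $\cS_\la^\tau(c)$ are
isoperimetric in $(\sph^{2n+1},g_\tau)$.

Conversely, an isoperimetric region $\Om$ of the Berger sphere is a minimizer
with $A=G$. Thus $B=0$, and $c$ is constant by \eqref{eq:dc} and
Lemma~\ref{lem:poincare}. By \eqref{eq:zeta} we have
$\partial\Om\subset\cS^\tau_\la(c)$, so $\Om$ is one of the two regions bounded
by this sphere.
\end{proof}

\begin{thebibliography}{99}

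\bibitem{agm} L.~Ambrosio, R.~Ghezzi and V.~Magnani, \emph{BV functions and sets
of finite perimeter in sub-Riemannian manifolds}, Ann. Inst. H. Poincar\'e Anal.
Non Lin\'eaire \textbf{32} (2015).

\bibitem{bp} C.~Bavard and P.~Pansu, \emph{Sur le volume minimal de
$\mathbb{R}^2$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{19} (1986).

\bibitem{bayle} V.~Bayle, \emph{A differential inequality for the isoperimetric
profile}, Int. Math. Res. Not. (2004).

\bibitem{bg} C.~P.~Boyer and K.~Galicki, \emph{Sasakian geometry}, Oxford
University Press, 2008.

\bibitem{cy} S.~Chanillo and P.~Yang, \emph{Isoperimetric inequalities \& volume
comparison theorems on CR manifolds}, Ann. Sc. Norm. Super. Pisa \textbf{8}
(2009).

\bibitem{ckl1} W.-C.~Chen, W.-T.~Kao and C.-K.~Lien, \emph{The sharp
isoperimetric inequality in the first Heisenberg group}, arXiv:2610.07632.

\bibitem{ckl2} W.-C.~Chen, W.-T.~Kao and C.-K.~Lien, \emph{The isoperimetric
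inequality in higher-dimensional Heisenberg groups}, arXiv:2610.03905.

\bibitem{em} J.~M.~Espinar and P.~Mira, \emph{The isoperimetric problem in the
Riemannian Heisenberg $3$-space}, arXiv:2611.08309.

\bibitem{hr1} A.~Hurtado and C.~Rosales, \emph{Area-stationary surfaces inside
the sub-Riemannian three-sphere}, Math. Ann. \textbf{340} (2008),
arXiv:math/0608067.

\bibitem{hr2} A.~Hurtado and C.~Rosales, \emph{An instability criterion for
volume-preserving area-stationary surfaces with singular curves in sub-Riemannian
$3$-space forms}, arXiv:2002.12057.

\bibitem{hr3} A.~Hurtado and C.~Rosales, \emph{Area-minimizing properties of
Pansu spheres in the sub-Riemannian $3$-sphere}, arXiv:2106.05661.

\bibitem{maggi} F.~Maggi, \emph{Sets of finite perimeter and geometric
variational problems}, Cambridge University Press, 2012.

\bibitem{mr} F.~Morgan and M.~Ritor\'e, \emph{Isoperimetric regions in cones},
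Trans. Amer. Math. Soc. \textbf{354} (2002).

\bibitem{pansu} P.~Pansu, \emph{An isoperimetric inequality on the Heisenberg
group}, Rend. Sem. Mat. Univ. Politec. Torino, Special Issue (1983), 159--174.

\bibitem{rr} M.~Ritor\'e and C.~Rosales, \emph{Area-stationary surfaces in the
Heisenberg group $\mathbb{H}^1$}, Adv. Math. \textbf{219} (2008).

\bibitem{simmons} D.~Simmons, \emph{Regularity of almost-minimizers of
H\"older-coefficient surface energies}, Discrete Contin. Dyn. Syst. \textbf{42}
(2022).

\bibitem{tu} F.~Torralbo and F.~Urbano, \emph{Compact stable constant mean
curvature surfaces in homogeneous $3$-manifolds}, Indiana Univ. Math. J.
\textbf{61} (2012); see also arXiv:0906.1439.

\end{thebibliography}

\end{document}
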